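\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\operatorname{ex}}

\begin{document}

\title{On absolutely normal numbers with discrepancy\\ of order $(\log N)^{3/2}/N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct a real number $x$ such that, for every integer $b\ge2$, the first $N$ terms of $(b^nx \bmod 1)_{n\ge0}$ have discrepancy $O((\log N)^{3/2}/N)$. Its digits can be computed in quasi-polynomial time. The best previous bounds were $O(N^{-1/2})$ for all bases at once and $O((\log N)^2/N)$ for a single base. The new order is an exact threshold. The numbers that attain it in all bases form a set of Hausdorff dimension one, whereas those with discrepancy $o((\log N)^{3/2}/N)$ in even one base form a set of packing dimension zero.
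\end{abstract}

\section{Introduction and statement of results}

For a real number $x$ and an integer $b\ge2$, consider the discrepancy
\[
D_N(x,b)=\sup_{0\le\alpha<\alpha'\le1}\Big|\frac1N\#\{0\le n<N:\ \alpha\le\{b^nx\}<\alpha'\}-(\alpha'-\alpha)\Big|,
\]
where $\{\cdot\}$ is the fractional part. One calls $x$ normal in base $b$ if $D_N(x,b)\to0$, and absolutely normal if this holds for every $b$. We prove two theorems on the speed of this convergence.

\begin{theorem}\label{th:upper}
There is a real number $x$ such that for every integer $b\ge2$ there is a constant $C_b$ with
\[
D_N(x,b)\le C_b\frac{(\log N)^{3/2}}N\qquad\text{for all }N\ge2.
\]
The numbers with this property form a set of Hausdorff dimension $1$. For one of them, a deterministic algorithm computes the first $N$ binary digits in $\exp((\log N)^{O(1)})$ bit operations.
\end{theorem}

\begin{theorem}\label{th:lower}
The set of real $x$ such that $D_N(x,b)=o((\log N)^{3/2}/N)$ for at least one integer $b\ge2$ has packing dimension $0$, and hence Hausdorff dimension $0$.
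\end{theorem}

For almost all $x$ the discrepancy obeys a law of the iterated logarithm, with order $(\log\log N/N)^{1/2}$; see Philipp \cite{Ph} and Fukuyama \cite{Fu}. Levin \cite{L79} constructed an absolutely normal number with discrepancy $O((\log N)^3N^{-1/2})$. Aistleitner, Becher, Scheerer and Slaman \cite{ABSS} obtained $O(N^{-1/2})$, with an exponential-time algorithm. To our knowledge this has remained the best published bound for all bases at once. Theorem~\ref{th:upper} improves both the bound and the running time. The algorithms of \cite{BHS,LM} are faster, but come with no comparable discrepancy estimate.

Theorem~\ref{th:upper} is also new for a single base. There the record was Levin's $O((\log N)^2/N)$ \cite{L99}; see also \cite{BC}. Hofer and Larcher \cite{HL} showed that this is the exact order for Levin's binary number, and asked whether a smaller order is possible. By Schmidt's theorem \cite{Sch}, no sequence has discrepancy $o((\log N)/N)$. The exponent $3/2$ is familiar from Talagrand's small ball estimate for the Brownian sheet \cite{Ta}, and from Tusn\'ady's problem and online thinning; see Lei \cite{Lei} and the work of Nikolov, Wei, and Smirnov and Vershynin described there.

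As in \cite{ABSS}, we obtain $x$ from nested binary intervals. We choose them at random, with a bias that cancels earlier fluctuations. Biasing by Haar functions was used for independent points by Dwivedi, Feldheim, Gurel-Gurevich and Ramdas \cite{DFGR}. In our setting about $\log N$ word lengths must be corrected simultaneously, and the corrections interfere because words overlap. We therefore repay a fluctuation of the words of length $k$ only after a delay proportional to $b^k$. The corrections in force at one moment then come from disjoint periods of the past, and can be represented by independent random variables. Inserted into a suitable Markov measure, they have exactly the intended effect on average. Ridout's theorem keeps different bases from disturbing each other. The proof of Theorem~\ref{th:lower} combines an entropy inequality with Roth's $L^2$ method \cite{Ro} and a Riesz product in the manner of Hal\'asz \cite{Ha}.

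Korobov asked for the smallest possible order of $D_N(x,b)$ in one base, and Bugeaud asked whether it can be attained in all bases at once (see \cite{ABSS}). Our theorems settle the versions of both questions in which sets of dimension zero are disregarded. Two problems remain open.
\begin{itemize}
\item Is the exceptional set in Theorem~\ref{th:lower} empty?
\item Can a number as in Theorem~\ref{th:upper} be computed in polynomial time?
\end{itemize}

\section{Definitions and lemmas}

Fix a base $b$ and a large integer $m$. Words have digits in $\{0,\dots,b-1\}$ and are often regarded as placed on an interval of positions. We write $U$ for the uniform measure on words, and $\nu(f)$ for the integral of $f$ with respect to $\nu$. The \emph{level} of a word $e$ is its length $|e|$. The \emph{interior} of $e=awa'$, with digits $a,a'$, is $w$; it is empty if $|e|\le2$.

The indicator $\one_{n,e}$ that $e$ starts at position $n$ is a product of $|e|$ indicators of digits. Subtracting $1/b$ from the first and from the last factor (once, if $|e|=1$) defines $\psi_{n,e}$. Two such functions are orthogonal under $U$ unless they have the same position, level and interior.

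For a digit $a$ and $\alpha\in[0,1]\cap b^{1-m}\mathbb Z$ put
\[
g(y)=g_{a,\alpha}(y)=\big(\one[y_1=a]-1/b\big)\,\one[0.y_2\dots y_m<\alpha].
\]
Let $g_n$ be $g$ applied to the digits from position $n$ on. Let $\hat g(e)$ be the change in the conditional mean of $g$ under $U$ when the last digit of the prefix $e$ is revealed. Then $\hat g$ sums to zero over the first digit and over the last digit, so
\begin{equation}\label{eq:g}
g_n=\sum_e\hat g(e)\one_{n,e}=\sum_e\hat g(e)\psi_{n,e},\qquad U(\psi_{n,e}\,g_{n'})=b^{-|e|}\hat g(e)\one[n=n'].
\end{equation}
Any sum of $\hat g$ over consecutive prefixes of one sequence has modulus at most $1$. Moreover, $\hat g$ vanishes outside the \emph{branch} of $\alpha$. This is the set of words of level at most $m$ whose interior is a prefix of the expansion of $\{\alpha\}$. A branch has at most $b^2$ words of each level.

Fix periodic sequences $\omega:\mathbb Z\to\mathbb Q\cap[-1,1]$ which form an orthogonal basis of the space of all periodic sequences. We call them \emph{weights}, and write $\bar\omega$ for the mean of $\omega^2$. They will take care of the powers of $b$.

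Let $n_0<n_1<\cdots$ satisfy $19m\le n_{t+1}-n_t\le20m$. \emph{Slot} $t$ is the set of positions $(n_t,n_{t+1}]$, and $u_t$ denotes a word on $(n_t,n_{t+1}+m]$. Put $\gamma=1.1/b$. A law for $u_t$ is \emph{regular} if
\begin{itemize}
\item[(R1)] given any initial segment of $u_t$, any prescribed next $d$ digits have conditional probability between $\frac13(0.9/b)^d$ and $3\gamma^d$;
\item[(R2)] its density with respect to $U$ depends only on the positions in $(n_t+m,n_{t+1}]$.
\end{itemize}
Fix $P\ge1$. A \emph{stream} is a residue class of slots modulo $P$. A \emph{strategy} assigns to each $t$ a regular law $\nu_t$, determined by the words $u_{t'}$ with $t'\le t-P$. A \emph{test} is a running product $\prod f_t(u_t)$ along one stream, where $f_t\ge0$ is determined by the same words and $\nu_t(f_t)\le1$. The next lemma is the core of the paper. It is proved in Section~\ref{sec:main}.

\begin{lemma}\label{le:main}
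Fix $b$, $P$, finitely many weights $\omega$, and numbers $\delta_\omega>0$. Let $m$ exceed a suitable computable function of these data, and let $b^{m-2}\le N\le b^m$. Suppose that the weights own disjoint sets of slots, and that every interval of $n\ge m^{1/3}$ slots contains at least $\delta_\omega n$ slots owned by $\omega$. Then there are a strategy, with $\nu_t=U$ on slots without an owner, and at most $N^4$ tests, with the following property. If $T\le N$ and no test has exceeded $N^5$ up to time $T$, then for each $\omega$ and each $g$,
\[
\Big|\sum_{t\le T}G_t(u_t)\Big|\le Cm^{3/2},\qquad\text{where }G_t=\sum_{n_t<n\le n_{t+1}}\omega(n)g_n .
\]
The constant $C$ depends only on $b,P,\omega,\delta_\omega$, and not on the other weights.
\end{lemma}

We need three tools. The first is Khasminskii's lemma.

\begin{lemma}\label{le:kh}
Let $y_i\ge0$ be adapted to a filtration $(\mathcal G_i)$, with $\E[\sum_{i\ge j}y_i\mid\mathcal G_j]\le B$ for all $j$. Then $Y=\sum y_i$ satisfies $\E Y^k\le k!\,B^{k-1}\E Y$ for all $k\ge1$.
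\end{lemma}

\begin{proof}
Use $Y^k\le k!\sum_{i_1\le\dots\le i_k}y_{i_1}\cdots y_{i_k}$ and sum over $i_k,\dots,i_2$ in turn.
\end{proof}

The second tool turns a martingale into independent signs. Let $\Delta_i=(\Delta_i(e))_e$ be vector-valued martingale differences with $\sum_e|\Delta_i(e)|\le2$. Give each coordinate $e$ an empty \emph{stack} with finitely many places. At step $i$, using fresh auxiliary randomness, select at most one coordinate, choosing $e$ with probability $|\Delta_i(e)|/2$. Write the sign of $\Delta_i(e)$ in the first free place of its stack, if there is one. Let $\Lambda_i$ be the law, for given $\Delta_1,\dots,\Delta_i$, of the array obtained after step $i$ by filling all free places with independent fair signs.

\begin{lemma}\label{le:stack}
The law $\Lambda_0$ is uniform, and $(\Lambda_i)$ is a measure-valued martingale.
\end{lemma}

\begin{proof}
Condition on the past, including the auxiliary choices. The positive and negative parts of $\Delta_i(e)$ have the same conditional mean. Hence, given the selected stack, the sign written is fair, just like the filling that it replaces.
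\end{proof}

The third tool imitates, on average, the density $1+\sum\theta_{n,e}\psi_{n,e}$, even when that expression is far from positive.

\begin{lemma}\label{le:markov}
There is $c_0=c_0(b)>0$ with the following property. Let $k_0,R,\ell\ge1$ and $k_i=k_0+2Ri$. Consider words on a finite interval of positions. Let $\theta_{n,e}$ be random variables, indexed by the words $e$ placed at $n$ inside this interval, which vanish unless $|e|\le2\ell$ and $k_i<|e|\le k_i+R$ for some $i\ge0$. Assume that
\begin{itemize}
\item[(i)] the families belonging to different levels are independent;
\item[(ii)] $\E\theta_{n,e}=0$, $|\theta_{n,e}|\le c_0R^{-2}$ and $\E\theta_{n,e}^2\le c_0/\ell$;
\item[(iii)] for each word $y$ on the whole interval, the $\theta_{n,e}$ for which the interior of $e$ occurs in $y$ at $n+1$ are independent.
\end{itemize}
Then each value of $\theta$ determines a probability measure $\mu_\theta$ on words. It is uniform on any $k_0$ consecutive positions, and each digit has conditional probabilities in $[0.9/b,1.1/b]$ given the earlier ones. For every placed word $v$ and every $k\ge|v|-R$,
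\begin{equation}\label{eq:linear}
\E\big[\mu_\theta(v)\bigm|\theta_{n,e}:|e|\ge k\big]=U\Big(\one_v\Big(1+\sum_{n,\ |e|\ge k}\theta_{n,e}\psi_{n,e}\Big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
All words in this proof are placed. For $w$ starting at $n+1$ put $M_w(a,a')=\sum_{|e|=|w|+2}\theta_{n,e}\psi_{n,e}(awa')$. This matrix has zero row and column sums. We construct $\mu_0=U,\mu_1,\dots$, with $\mu_i$ Markov of order $k_i-1$, and let $\mu_\theta$ be their final value.

Let $p_i^-(a|y)$ and $p_i^+(a'|y)$ be the conditional laws under $\mu_i$ of the digits just before and just after $y$. For $k_i<|w|+2\le k_i+R$, put $\kappa(w)=1$ if all the numbers $bp_i^\pm(\cdot|w)$ lie in $[0.95,1.05]$, and $\kappa(w)=0$ otherwise. Put $\bar\kappa(w)=b^{|w|}\E[\mu_i(w)\kappa(w)]$. We show below, as part of the induction, that $\bar\kappa(w)\ge1/2$. For $|v|\le k_{i+1}$ define
\[
\mu_{i+1}(v)=\mu_i(v)(1+\Gamma_i(v)),\qquad
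\Gamma_i(v)=\sum_{awa'\subset v}\frac{\kappa(w)M_w(a,a')}{\bar\kappa(w)\,b^2\,p_i^-(a|w)\,p_i^+(a'|w)} ,
\]
where the sum is over the subwords of level in $(k_i,k_i+R]$. It has at most $2R^2$ terms, so $|\Gamma_i|\le0.01$ if $c_0$ is small. By the Markov property of $\mu_i$ and the zero sums of $M_w$, these marginals are consistent under deletion of the first or last digit. They therefore define a Markov measure of order $k_{i+1}-1$. By induction, $\mu_i(v)$ depends only on the $M_w$ with $w$ inside the interior of $v$.

Let $y'$ be the suffix of $y$ of length $\min(|y|,k_{i+1}-1)$. Then
\begin{align}
p_{i+1}^+(a'|y)&=p_i^+(a'|y)\frac{1+\Gamma_i(y'a')}{1+\Gamma_i(y')}\notag\\
&=p_i^+(a'|y)+\frac1{1+\Gamma_i(y')}\sum_{aw\text{ suffix of }y'}\frac{\kappa(w)M_w(a,a')}{\bar\kappa(w)b^2p_i^-(a|w)},\label{eq:incr}
\end{align}
with the same range of levels. A change occurs only if some $\kappa(w)=1$, and in that case $p_i^+(a'|y)=p_i^+(a'|w)\in[0.95/b,1.05/b]$. So all conditional probabilities stay in $[0.9/b,1.1/b]$.

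Extend $y$ to a word on the whole interval, and condition on the matrices of its subwords that end before $y$ does. This determines $\mu_i(y)$. The coefficient of $M_w$ in \eqref{eq:incr} then depends only on matrices of suffixes of $y$ used in earlier steps. By (ii) and (iii), $p_i^+(a'|y)$ is a martingale in $i$, with conditional mean $1/b$ and variance $O_b(c_0)$. The symmetric statement holds for $p_i^-$. Removing digits one at a time gives $\E\mu_i(y)=b^{-|y|}$. For small $c_0$, Chebyshev's inequality on each side gives $\E[\mu_i(w)(1-\kappa(w))]\le b^{-|w|}/2$. This completes the induction.

Finally, let $k_i<|v|\le k_{i+1}$, so that $\mu_\theta(v)=\mu_{i+1}(v)$. The term of $\mu_i(v)\Gamma_i(v)$ belonging to $v=y\,awa'\,y'$ equals
\[
\frac{M_w(a,a')}{\bar\kappa(w)b^2}\,\kappa(w)\mu_i(w)\,\mu_i(y\mid aw)\,\mu_i(y'\mid wa').
\]
Average over the levels at most $k_i-R$, removing the digits of $y'$ and $y$ from the outside as above. The result is $b^{-|v|}M_w(a,a')$. These levels are all smaller than $|v|-R$, and averaging over the other levels below $k$ gives \eqref{eq:linear}. For $|v|\le k_0$ we have $\mu_\theta(v)=b^{-|v|}$.
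\end{proof}

\section{Proof of Lemma~\ref{le:main}}\label{sec:main}

When we deal with a weight $\omega$, the constants $c,C>0$ depend only on $b,P,\omega,\delta_\omega$. All estimates are for sufficiently large $m$.

\subsection{Bands and martingale steps}

Let $Q$ be a common period of the weights and $R=\lceil(\log m)^2\rceil$. Let $S$ be a multiple of $4Q$ between $(\log m)^3$ and $2(\log m)^3$. Divide the levels $1,\dots,m$ into the \emph{low band} $(0,S]$, of scale $\ell=S$, and the \emph{high bands} $(\ell,\min(2\ell,m)]$, of scales $\ell=S,2S,4S,\dots$. A word in a high band is \emph{periodic} if its interior has a period at most $\ell/4$. All other words, including those of the low band, are \emph{ordinary}.

For each band, place in $(n_t+m,n_{t+1}]$ a row of $Z=\lceil m/\ell\rceil$ \emph{blocks} of length $4\ell$, separated by gaps of length $4\ell$. Number them by $z=0,\dots,Z-1$. \emph{Zone} $z$ consists of the positions $(\ell,5\ell/4]$ of block $z$. Every law $\nu_t$ will belong to a band (with $U$ in the low band), and will satisfy:
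\begin{itemize}
\item[(R3)] The density depends only on the blocks. In the low band the blocks are independent. In a high band, the law is uniform on any set of positions that meets each block in an interval of length at most $\ell$.
\end{itemize}
Sort the positions $n$ of slot $t$ into $6S$ \emph{classes} according to $n\bmod S$ and $\lfloor n/\ell\rfloor\bmod6$, where $\ell$ is the scale of $\nu_t$. By (R3), the words on $[n,n+S)$, for $n$ in one class, are independent.

Fix a weight and put $X_t(e)=\sum_{n_t<n\le n_{t+1}}\omega(n)(\one_{n,e}-\nu_t(\one_{n,e}))$. For ordinary $e$ we split $X_t(e)$ into martingales indexed by $0\le s<21m$.
\begin{itemize}
\item In the low band, $s<6S$ numbers the classes. The steps are $\Delta_n(e)=\omega(n)(\one_{n,e}-\nu_t(\one_{n,e}))$, for $n$ in class $s$.
\item In a high band, let $\mathcal G_i$ be generated by the digits of $u_t$ up to position $i$. The steps are
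\[
\Delta_i(e)=\omega(n)\big(\nu_t(\one_{n,e}|\mathcal G_i)-\nu_t(\one_{n,e}|\mathcal G_{i-1})\big),\qquad n=i+s-|e|+1,
\]
with $\Delta_i(e)=0$ if $n$ is outside the slot.
\end{itemize}
In both cases, summing over $s$ and over the steps gives $X_t(e)$, and $\sum_{|e|=k}|\Delta_i(e)|\le2$. We assign $\Delta_i(e)$ to the pair $(n,e)$ and to the zone $(n-n_t)\bmod Z$.

\begin{lemma}\label{le:steps}
Fix $t$ and $s$, and let $\mathcal B$ be the set of ordinary words of one branch in one band. Put $\beta_s=2S$ in the low band and $\beta_s=C(s+1)^{-24}$ in a high band. Then $\sum_{e\in\mathcal B}|\Delta_i(e)|\le\beta_s$. For any set of pairs $(n,e)$ with $e\in\mathcal B$, the sum $Y$ of the $|\Delta_i(e)|$ assigned to them satisfies
\[
\nu_t\big(\exp(Y/4S)\big)\le\exp\Big(S^{-1}\sum_{(n,e)}\nu_t(\one_{n,e})\Big).
\]
\end{lemma}

\begin{proof}
We have $\nu_t(Y)\le2\sum\nu_t(\one_{n,e})$. In the low band the claims follow from independence and $\exp(y)\le1+2y$ on $[0,1]$.

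In a high band, let $\pi_{i,d}$ be the expected number, given $\mathcal G_i$, of words of $\mathcal B$ that end at $i+d$. We claim that $\pi_{i,d}\le C(d+1)^{-24}$. For $\ell/10\le d\le21m$, (R1) gives $\pi_{i,d}\le3b^2\ell\gamma^{\ell/10}$, which suffices because $\ell\ge(\log m)^3$.

For $d<\ell/10$, each word contributes at most $3\gamma^d$. Level $k$ contributes only if the prefix of $\alpha$ of length $k-2-d$ ends at $i-1$. Let $h\le\infty$ be the greatest length of a prefix of $\alpha$ with a period at most $\ell/4$. If levels $k'<k\le k'+\ell/4$ both contribute, then the longer prefix has period $k-k'$. As the word is ordinary, $k-2-d\le h<k-2$. So at most $d+4$ levels contribute, and the claim follows.

Now $\sum_{e\in\mathcal B}|\Delta_i(e)|\le\pi_{i,s}+\pi_{i-1,s+1}$, and Lemma~\ref{le:kh} applies with $B=C$.
\end{proof}

\subsection{Channels}

A weight $\omega$ of period $r$ divides its slots among the following \emph{channels}.
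\begin{itemize}
\item A \emph{main channel} for each band, stream and $s$. In a high band there are two of these, one for each parity of $\lceil(k-\ell)/R\rceil$, and each handles only the levels $k$ of that parity.
\item A \emph{periodic channel} for each high band, stream and $0\le s<s_1=\ell/(4r)$.
\item A \emph{remainder channel} for each band, with $s=0$.
\end{itemize}
There are at most $m^2$ channels in all. The \emph{share} $q$ of a channel is the largest power of $2$ not exceeding $q_0(\ell/m)^{1/20}(s+1)^{-2}$. Choose $q_0=q_0(P)\le1$ so that the shares of each weight sum to at most $1$. We can then give the channels disjoint arithmetic progressions, of differences $1/q$, in the list of slots of $\omega$. In unused slots $\nu_t=U$.

Put $K=m^{10}$ for a remainder channel and $K=Aq^{-10}$ otherwise, where $A=A(b,P,\omega,\delta_\omega)$ is a large integer. Put $L=K\ell$. For main and periodic channels,
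\begin{equation}\label{eq:param}
K\le m^{21},\qquad q^2L\ge q^{-8}\ell\ge m^{2/5},\qquad \sqrt L\le C\sqrt{Am}\,(\ell/m)^{1/4}(s+1)^{10}.
\end{equation}

The \emph{windows} of level $k$ are the intervals of slots $W=[iKb^k,(i+1)Kb^k)$, $i\in\mathbb Z$. The \emph{source} of $W$ is $W^-=W-3Kb^k$. If $t\in W$ and $t'\in W^-$, then
\begin{equation}\label{eq:delay}
2Kb^k<t-t'<4Kb^k .
\end{equation}
Thus, for a given $t$, the sources of different levels are disjoint, and higher levels come earlier. Let $N_W$ be the number of slots of the channel in $W$. For windows with $i\ge0$ we have $N_W\ge\delta_\omega q|W|/2$, because $q|W|\ge m^{1/3}$. Hence
\[
\lambda_W:=\frac{4b^k}{\ell N_W\bar\omega}\le\frac C{qL}.
\]

A \emph{cell} is a triple $(W,z,e)$, with $W$ and $e$ of the same level. Its sum $\Sigma_{W,z,e}$ is defined as follows, negative slots contributing nothing.
\begin{itemize}
\item In a main channel, $e$ is ordinary. The sum is that of the $\Delta_i(e)$ of index $s$ assigned to zone $z$, over all slots of the stream in $W$. Let $Y_{W,z,e}$ be the sum of their moduli.
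\item In a periodic channel, $e$ is periodic and $\Sigma_{W,z,e}=Z^{-1}\sum X_t(e)$, over all slots of the stream in $W$.
\item In a remainder channel, $\Sigma_{W,z,e}=\one[z=0]\sum_{t\in W}\varrho_t(e)$, with $\varrho_t$ defined in \eqref{eq:rem}.
\end{itemize}
In a slot $t$ of the channel we would like to use the signed measure $\nu_t^0$ with density
\begin{equation}\label{eq:ideal}
1-\sum_e\lambda_W\sum_z\Sigma_{W^-,z,e}\sum_{n\in\text{zone }z}\omega(n)\psi_{n,e},
\end{equation}
where $W$ is the window of level $|e|$ containing $t$.

In a periodic channel we modify $\psi_{n,e}$ in this formula. Let $e=awa'$, and let $\dots a_2a_1\,w\,a_1'a_2'\dots$ be the periodic continuation of $w$. It is unique by the theorem of Fine and Wilf. For $0<s<s_1$ put $d=sr$. Let $e^-$ arise from $e$ by replacing $a$ with $a_{d+1}\dots a_1$, let $e^+$ arise by replacing $a'$ with $a'_1\dots a'_{d+1}$, and let $e^\pm$ arise by doing both. Define
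\[
\psi^{[s]}_{n,e}=\psi_{n,e}-\tau\psi_{n-d,e^-}-\tau'\psi_{n,e^+}+\tau\tau'\psi_{n-d,e^\pm},\qquad \tau=\frac{b\one[a=a_1]-1}{b-1},
\]
with $\tau'$ defined likewise from $a',a_1'$. This is the indicator of $w$ times a left and a right factor. It vanishes if the periodic pattern continues for $d+1$ digits on either side of $w$. Put
\[
\hat g^{[s]}(e)=\hat g(e)-b^{-d}\tau\hat g(e^-)-b^{-d}\tau'\hat g(e^+)+b^{-2d}\tau\tau'\hat g(e^\pm).
\]
Also put $\psi^{[0]}=0$, $\hat g^{[0]}=0$, $\psi^{[s_1]}=\psi$ and $\hat g^{[s_1]}=\hat g$. The periodic channel of index $s$ uses $\psi^{[s+1]}-\psi^{[s]}$ in \eqref{eq:ideal}.

The actual laws $\nu_t$ are defined in the next subsection. The remainder for the weight $\omega$ is
\begin{equation}\label{eq:rem}
\varrho_t(e)=(\nu_t-\nu_t^0)\Big(\sum_{n_t<n\le n_{t+1}}\omega(n)\psi_{n,e}\Big)
\end{equation}
if $t$ belongs to a main or periodic channel of any weight, and $\varrho_t=0$ otherwise.

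By \eqref{eq:g}, $G_t(u_t)-\nu_t(G_t)=\sum_e\hat g(e)X_t(e)$. A zone has length divisible by $Q$, so $\nu^0_t(G_t)=0$ in the channels of other weights. In a channel of $\omega$,
\[
\nu_t^0(G_t)=-\sum_{z,e}N_W^{-1}\,\hat g(e)\,\Sigma_{W^-,z,e}.
\]
Here and in \eqref{eq:ledger}, $\hat g$ means $\hat g^{[s+1]}-\hat g^{[s]}$ in a periodic channel. Consequently, if the remainder channels use $\nu_t=\nu_t^0$ up to time $T$, then
\begin{equation}\label{eq:ledger}
\sum_{t\le T}G_t(u_t)=\sum_{\text{channels of }\omega}\ \sum_{(W,z,e)}p_W\,\hat g(e)\,\Sigma_{W,z,e}.
\end{equation}
In this identity the sums $\Sigma$ are stopped at $T$, and $p_W$ is the proportion of the channel's slots in the window with source $W$ that come after $T$. Only the last four windows of each level matter. We call their cells \emph{pending}.

\subsection{The strategy}

The constants in this subsection do not depend on $A$.

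\emph{Main channels.} Give each cell a stack of $300L$ places. Fill the stacks as in Lemma~\ref{le:stack}, with independent auxiliary randomness for different levels and zones. This gives a law $\Lambda_W$ for the stacks of $W$, which is a product over the zones. Let $\Theta$ be the sum of the signs in a stack, truncated to $[-qL/S^4,qL/S^4]$. For a slot $t$ of the channel put
\[
\theta_{n,e}=-2\lambda_W\,\omega(n)\,\Theta_{W^-,z,e}\qquad(n\in\text{zone }z),
\]
and let all other $\theta_{n,e}$ vanish. Always $|\theta_{n,e}|\le S^{-3}$.

Suppose for a moment that all stacks are uniform. Then $\E\theta_{n,e}=0$ and $\E\theta_{n,e}^2\le C/(q^2L)\le C/(A\ell)$. In a high band, the interior of an ordinary word cannot occur at two positions less than $\ell/4$ apart, so (iii) of Lemma~\ref{le:markov} holds on each block. For large $A$ that lemma, with $k_0=\ell$ or $\ell+R$, gives a measure $\mu_\theta$ on each block. In the low band we simply give $\mu_\theta$ the density $1+\sum\theta_{n,e}\psi_{n,e}$. This lies within $1/S$ of $1$, and \eqref{eq:linear} holds trivially.

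Take the product of these measures over the blocks, with uniform digits elsewhere. Define $\nu_t$ as its average when the stacks of the various levels are independent with their actual laws $\Lambda_{W^-}$. Let $\nu_t^1$ be given by \eqref{eq:ideal} with $2\Lambda_{W^-}(\Theta)$ in place of $\Sigma$.

\emph{Periodic channels.} Damp the running sum of the $X_t(e)$ in each window. If the damped sum has current value $y$, multiply the next term by $\min(1,(2-|y|/(C_1m\sqrt K))_+)$. Here $C_1=C_1(b)$ is fixed in Section~\ref{sec:per}. The damped sum is a martingale bounded by $Cm\sqrt K$. Let $\nu_t^1$ be given by \eqref{eq:ideal} with the damped sums, and write its density as $1+\sum_zF_z$.

The interiors of all words starting in a zone cover the positions $(5\ell/4,7\ell/4]$ of its block. Call the block \emph{clean} if the word on these positions has no period at most $\ell/4$. On a clean block $F_z=0$. Otherwise, by Fine and Wilf, all contributing interiors lie in one maximal periodic stretch. Their ends must be within $O(s+1)$ of the ends of this stretch. (For $s=s_1-1$ this is trivial.) Hence, for large $A$,
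\[
|F_z|\le C(s+1)^2\,\frac1{qL}\,\frac{m\sqrt K}Z\le\frac C{\sqrt A}\le\frac14 .
\]
Let $\chi_z$ be the indicator that block $z$ is clean, divided by its mean under $U$. This mean is at least $1-2b^{-\ell/4}$. Give $\nu_t$ the density
\[
1+\sum_zF_z\prod_{z'\ne z}\chi_{z'}.
\]
At most one term of the sum is nonzero, so the density lies in $[1/2,3/2]$.

\emph{Remainder channels.} Use \eqref{eq:ideal} with each $\Sigma$ truncated to $[-m^2,m^2]$. As $K=m^{10}$, this density also lies in $[1/2,3/2]$.

All these laws satisfy (R1) and (R2). They satisfy (R3) by the product structure, Lemma~\ref{le:markov}, and the fact that $\psi_{n,e}$ is orthogonal to every function of fewer than $|e|$ consecutive digits. By \eqref{eq:delay} they form a strategy.

\subsection{Averaging over the lower levels}

From now on we assume that no test has exceeded $N^5$ up to time $T$. We introduce the tests as we need them, for every $T\le N$ and every choice of the parameters involved. A product of factors $1+\eta y_i$, with martingale differences $y_i$ and $|\eta y_i|\le1/2$, is a test. Since $\log(1+y)\ge y-y^2$ for $|y|\le1/2$, the tests for $\pm\eta$ give
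\begin{equation}\label{eq:test}
\Big|\sum y_i\Big|\le\eta\sum y_i^2+Cm/\eta.
\end{equation}

\begin{lemma}\label{le:avg}
Let $v$ be a word of level $j\le m$, let $\omega$ be any of the weights, and let $I\subset[0,T]$ be an interval of at most $m^{22}b^j$ slots. With $n-n_t$ fixed,
\[
\sum_{t\in I}\nu_t(\one_{n,v})\le2|I|b^{-j}+1,\qquad\Big|\sum_{t\in I}(\nu_t-\nu_t^1)\big(\omega(n)\psi_{n,v}\big)\Big|\le m^{-3}.
\]
The second sum runs over the slots of main and periodic channels.
\end{lemma}

\begin{proof}
Let $\phi_t$ be $\one_{n,v}$ or $\omega(n)\psi_{n,v}$. In a main channel, define $\nu_{t,k}$ like $\nu_t$, but with uniform stacks at the levels below $k$. For $k\ge j-R$, the value of $\nu_{t,k}(\phi_t)$ is given by the linear formula \eqref{eq:linear}. This remains true if $v$ meets two blocks, for then $j>4\ell$ and all levels are averaged. Therefore
\[
\nu_{t,j-R}(\one_{n,v})\le2b^{-j},\qquad \nu_{t,j-R}(\psi_{n,v})=\nu_t^1(\psi_{n,v}).
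\]
It remains to sum $E_{t,k}=(\nu_{t,k}-\nu_{t,k+1})(\phi_t)$ over $k<j-R$ and over $t$. By \eqref{eq:linear}, $\nu_{t,k}$ is uniform on $k-1$ consecutive digits. With (R1) this gives
\begin{equation}\label{eq:E}
|E_{t,k}|\le m^2b^{-k}\gamma^{j-k}.
\end{equation}
In all other slots $\nu_t\le2U$. In a periodic channel, let $E_{t,k}$ be the part of $(\nu_t-\nu^1_t)(\phi_t)$ that comes from cells of level $k$. It vanishes unless $v$ meets two blocks, in which case $k<j-R$. It too satisfies \eqref{eq:E}.

Fix the channel and $k$. Let $E_W$ be the sum of $E_{t,k}$ over the channel's slots in $W\cap I$. In a main channel, $E_W$ is a linear function of $\Lambda_{W^-}$ that vanishes at the uniform law. Its coefficients depend only on higher levels, so by \eqref{eq:delay} they are known before $W^-$ begins. By Lemma~\ref{le:stack}, $E_W$ is the final value of a martingale that starts at $0$ and runs along the stream during $W^-$. The same holds in a periodic channel, by linearity in the damped sums.

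These martingales are bounded by $B=m^{23}\gamma^{j-k}$, and at most $B'=m^{23}b^{j-k}$ windows meet $I$. Apply \eqref{eq:test} to the $E_W$, with $\eta=1/(2B\sqrt{B'})$. This gives $|\sum_WE_W|\le m^{36}(1.1/\sqrt b)^{j-k}$. The sum of these bounds over $j-k>R$ and over all channels is less than $m^{-3}$.
\end{proof}

\subsection{The main channels}\label{sec:ord}

Fix a main channel and a branch. Call a cell on this branch \emph{recent} if its window, of level $k$, meets $(T-m^{22}b^k,T]$. There are at most $m^{25}$ recent cells. At most $21\ell$ positions of a slot are assigned to a zone. By Lemma~\ref{le:avg}, the probabilities $\nu_t(\one_{n,e})$ belonging to one cell thus sum to at most $63L$. For a set $\mathcal C$ of cells on the branch and coefficients $\zeta\in[-1,1]^{\mathcal C}$, Lemma~\ref{le:steps} provides tests which give
\begin{equation}\label{eq:cells}
\sum_{\mathcal C}Y\le252L|\mathcal C|+CmS,\qquad\Big|\sum_{\mathcal C}\zeta\,\Sigma\Big|\le\eta\beta_s\sum_{\mathcal C}Y+\frac{Cm}\eta\qquad(\eta\beta_s\le1/2).
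\end{equation}

First take the pending cells, with $\zeta=p_W\hat g(e)$ and $\eta=(\beta_sL)^{-1/2}$. There are at most $4b^2\ell Z\le Cm$ of them. So the channel contributes at most $Cm\sqrt{\beta_sL}$ to \eqref{eq:ledger}. In a high band, by \eqref{eq:param}, this is at most
\[
Cm^{3/2}(\ell/m)^{1/4}(s+1)^{-2}.
\]
The low band contributes $m^{5/4}S^{O(1)}$ in all. Thus the main channels contribute $O(m^{3/2})$.

Next we bound the \emph{errors} $|\Sigma-2\Lambda_W(\Theta)|$ of the recent cells with completed windows. Call such a cell \emph{bad} if $Y>300L$ or $|\Sigma|>qL/S^4$. If a cell is not bad, the values sent to its stack are independent elements of $\{0,\pm1\}$. Their sum has mean $\Sigma/2$, and the expected number of nonzero values is at most $150L$. By Bernstein's inequality, overflow of the stack or truncation of its sum has probability at most $C\exp(-cq^2L/S^8)$. By \eqref{eq:param} the error is at most $\exp(-m^{1/3})$.

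Use \eqref{eq:cells} for all sets of at most $m^{3/4}$ recent cells, with all signs $\zeta=\pm1$ and $\eta=qS^{-6}$. For each $T$ and each branch this requires $N^{o(1)}$ tests. If all cells of $\mathcal C$ have $Y>300L$, then $L|\mathcal C|\le CmS$. If all have $|\Sigma|>qL/S^4$, then, as $\beta_s\le2S$,
\[
qS^{-4}L|\mathcal C|\le2qS^{-5}\big(252L|\mathcal C|+CmS\big)+CmS^6/q .
\]
In both cases $L|\mathcal C|\le CmS^{10}q^{-2}$, and in particular $|\mathcal C|\le m^{2/3}$. So the set of all bad cells is among those tested. Their errors sum to at most $\sum(Y+2L)\le CmS^{10}q^{-2}$.

If there is a bad cell at all, then $q^{-8}\le q^2L\le CmS^{10}$, so $q\ge m^{-0.13}$. At most $m^{0.13}$ channels of $\omega$ have so large a share. Hence
\begin{equation}\label{eq:errors}
\text{the errors of the recent cells on a branch, over all main channels of $\omega$, sum to at most }m^{1.4}.
\end{equation}

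\subsection{The periodic channels}\label{sec:per}

Let $V_t$ count the occurrences in $u_t$ of at most three prescribed words of length at least $\ell-1$. By (R1), Lemma~\ref{le:kh} applies to $V_t$ with $B=C(b)$. If $|H_t|\le V_t$ and $0<\eta\le c(b)$, expanding the exponential gives
\[
\nu_t\big(\exp(\pm\eta(H_t-\nu_t(H_t)))\big)\le\exp\big(C\eta^2\nu_t(V_t)\big).
\]
The corresponding tests yield, along a stream,
\begin{equation}\label{eq:per}
\Big|\sum_t\big(H_t-\nu_t(H_t)\big)\Big|\le C\eta\sum_t\nu_t(V_t)+Cm/\eta,\qquad C=C(b).
\end{equation}
Take $\eta=K^{-1/2}$ and use Lemma~\ref{le:avg}. All partial sums of $X_t(e)$ in a window are then at most $C_1m\sqrt K$ in modulus, for a suitable $C_1(b)$. So no damping takes place, and $\nu_t^1=\nu_t^0$.

The contribution of the channel to \eqref{eq:ledger} is $\sum_t(H_t-\nu_t(H_t))$, where
\[
H_t=\sum_n\omega(n)\sum_{k:\ e_{n,k}\text{ periodic}}p_W\,\big(\hat g^{[s+1]}-\hat g^{[s]}\big)(e_{n,k}).
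\]
Here $e_{n,k}$ is the word of length $k$ at position $n$ of $u_t$, and $W\ni t$ has level $k$. Let $k(t)$ be the least level of the band with $T-t<4Kb^k$; if there is none, $H_t=0$. By \eqref{eq:delay}, $p_W=0$ for $k<k(t)$ and $p_W=1$ for $k>k(t)$.

For fixed $n$, the periodic words $e_{n,k}$ are those with $k\le k^*$, for some $k^*$, and they share one periodic continuation. For $k<k^*$ the last digit follows this continuation. So $\tau$ is constant, $\tau'=1$, and each of $e,e^-,e^+,e^\pm$ runs through consecutive prefixes of one sequence. The inner sum therefore telescopes, and it is $O(b^{-s})$.

The inner sum vanishes unless $u_t$ carries at $n+1$ the word $\alpha_{d+1}\dots\alpha_{d+k(t)-2}$, for some $d\in\{0,sr,(s+1)r\}$. Hence $|H_t|\le Cb^{-s}V_t$, where $V_t$ counts these three words. Each value $k$ of $k(t)$ is taken on an interval of at most $4Kb^k$ slots, so Lemma~\ref{le:avg} gives $\sum_t\nu_t(V_t)\le CLm$. By \eqref{eq:per} with $\eta=L^{-1/2}$, the channel contributes at most $Cb^{-s}m\sqrt L$. By \eqref{eq:param}, the periodic channels contribute $O(m^{3/2})$ in all.

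\subsection{The remainder channels}

In \eqref{eq:rem} write $\nu_t-\nu_t^0=(\nu_t-\nu_t^1)+(\nu_t^1-\nu_t^0)$. By Lemma~\ref{le:avg}, the first part contributes at most $20m^{-2}$ to the sum of any remainder cell. The second part contributes only in the main channels of $\omega$. There a cell affects only the at most $b^2$ words with its level and interior, each by at most its error in total. The cells which affect pending remainder cells are recent.

By \eqref{eq:errors}, the pending remainder cells on a branch therefore satisfy $\sum|\Sigma|\le Cm^{1.4}$. This also holds at every earlier time. So the truncation at $m^2$ never acts, and \eqref{eq:ledger} is valid. Its right-hand side is $O(m^{3/2})$.

Each test is specified by at most two times, a word or a function $g$, and one of $N^{o(1)}$ further choices. Their number is at most $N^4$. This proves Lemma~\ref{le:main}.\qed

\section{Proof of Theorem~\ref{th:upper}}

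Enumerate the \emph{tasks} $(b,\omega)$, where $b\ge2$ is not a perfect power and $\omega$ is a weight. Distinct bases of this kind are multiplicatively independent. Fix $J\ge200$ and put $P=2J$.

We work in stages with parameters $M=2^i$, $N=2^M$ and $H=20M$, starting from a large $i$. A stage chooses, roughly, the binary digits of $x$ from place $\sqrt N$ to place $N$. It serves the first $B$ tasks, where $B$ will tend to infinity slowly. For each of their bases put
\[
m=\lceil\log_bN\rceil+1,\qquad n_t=\lfloor tH/\log_2b\rfloor,
\]
and let $u_t$ consist of the digits of $x$ in base $b$ on $(n_t,n_{t+1}+m]$. When $M$ is large in terms of $B$, we have $2^{(t-1)H}\le b^{n_t}\le2^{tH}$ and $b^{|u_t|}\le2^{2H}$, and a regular law gives each word mass at least $2^{-4H}$.

\emph{Round} $j$ passes from a half-open binary interval $\Omega_j$ of length $2^{-jJH}$ to a subinterval $\Omega_{j+1}$. The stage starts with the leftmost possible $\Omega_{j_0}$ inside the last interval of the previous stage, where $j_0=\lceil\sqrt N/(JH)\rceil$. It ends with $\Omega_{j_1}$, where $j_1=\lfloor N/(JH)\rfloor$. The slots $jJ+20\le t<(j+1)J+20$ are \emph{attached} to round $j$. Among them, only $t_j=(j+1)J-20$ may have an owner.

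\subsection{Separating the bases}

Call a round $j<j_1$ \emph{resonant} if
\[
|h\,b^{n_{t_j}}-h'\,{b'}^{\,n'_t}|<2^{(jJ+15)H}
\]
for two distinct bases $b,b'$ in use, a slot $t$ attached to the round, and integers $1\le h,h'\le2^{15H}$. Here $n'_t$ refers to the base $b'$.

\begin{lemma}\label{le:ridout}
For fixed $B$ and all large $M$, any $n$ consecutive rounds include at most $n/2+\log M$ resonant ones.
\end{lemma}

\begin{proof}
We use Ridout's theorem \cite{Ri} in the following form (see \cite[\S6.2]{BG}). For a finite set $\Pi$ of primes and $\eps>0$ there is $c>0$ such that all coprime positive integers $X\ne Y$ satisfy
\[
|1-X/Y|\prod_{p\in\Pi}|XY|_p\ge c\max(X,Y)^{-2-\eps}.
\]
Fix $L_0$, and suppose that rounds $j<j'\le j+L_0$ are resonant for the same pair $(b,b')$. In each, the ratio of the two terms is within $2^{(36-J)H}$ of $1$. Dividing one ratio by the other gives a number
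\[
\xi=(h_1/h_2)\,{b'}^{\,d'}b^{-d},\qquad 1\le h_1,h_2\le2^{30H},\qquad d=n_{t_{j'}}-n_{t_j},\qquad|\xi-1|\le2^{-160H}.
\]
Write $\xi=X/Y$ in lowest terms, and let $\Pi$ consist of the primes dividing $bb'$. Then $XY\prod|XY|_p\le2^{60H}$ and $\max(X,Y)\le2^{(L_0+3)JH}$. If $\xi\ne1$, Ridout's theorem with $\eps=1/((L_0+3)J)$ gives $|\xi-1|\ge c'2^{-61H}$. So $\xi=1$ when $M$ is large.

It follows that $|d\,v_p(b)-d'v_p(b')|\le30H$ for every prime $p$. By multiplicative independence $d\le C(b,b')H$, whence $j'-j\le C'(b,b')$, a bound independent of $L_0$. Choose $L_0\ge2\sum_{b,b'}(C'(b,b')+1)$. Then at most half of any $L_0$ consecutive rounds are resonant.
\end{proof}

In each stage take the largest $B\le\log M$ for which the conclusion of Lemma~\ref{le:ridout} holds and $M\ge M_0(B)$. Here $M_0$ is a computable threshold for all the other estimates. Then $B\to\infty$. Number the non-resonant rounds $j\ge j_0$ consecutively. Give the $i$th task the slots $t_j$ of those whose number is congruent to $2^{i-1}$ modulo $2^i$. In each base, Lemma~\ref{le:main} applies to the slots from $j_0J+20$ on, with $\delta=2^{-i-2}/J$ for the $i$th task.

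If $t_j$ is owned by a task with base $b$, let $\rho_j(x)$ be the density of $\nu_{t_j}$ in that base, evaluated at $u_{t_j}(x)$. Otherwise let $\rho_j=1$. Discard the candidates for $\Omega_{j+1}$ on which some word $u_t$ with $t\le t_j$, in some base in use, is not constant. Choose among the others with probability proportional to $\rho_j$.

\begin{lemma}\label{le:law}
For every base in use, every slot $t$ attached to a round $j\le j_1-2$, and every word $u$,
\[
\mathbb P(u_t=u\mid\Omega_j)\le(1+N^{-2})\,\nu_t(u).
\]
\end{lemma}

\begin{proof}
The word $u_t$ is determined by $\Omega_{j+2}$, and hence $\nu_t$ by $\Omega_j$. The function $\rho_j$ is at most $2^{2H}$. It has a period at most $2^{(21-J)H}|\Omega_j|$, over which its mean is $1$. The discarded proportion of $\Omega_j$ is at most $2B\cdot2^{-18H}$. The same holds in round $j+1$. Also, the set $\{u_t=u\}$ meets $\Omega_{j+1}$ in at most $2^{21H}$ intervals, on each of which the integral of $\rho_{j+1}-1$ is at most one period in modulus. Therefore
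\[
\mathbb P(u_t=u\mid\Omega_j)=\frac1{|\Omega_j|}\int_{\Omega_j}\rho_j(x)\,\one[u_t(x)=u]\,dx+O(2^{-15H}).
\]
If $\rho_j=1$, or if $\rho_j$ and $u_t$ refer to the same base, the integrand has a period at most $2^{-19H}|\Omega_j|$. By (R2) its mean is $\nu_t(u)$.

Otherwise they refer to bases $b\ne b'$. Then $\nu_t=U$ and the round is not resonant. For $x$ uniform in $\Omega_j$, the law of $(b^{n_{t_j}}x,{b'}^{\,n'_t}x)$ modulo $1$ has Fourier coefficients at most $2^{-15H}$ at all nonzero frequencies of height at most $2^{15H}$. By the Erd\H os--Tur\'an--Koksma inequality its discrepancy is at most $2^{-14H}$. The integrand is a combination of indicators of rectangles, with total weight at most $2^{2H}$.

In all cases the probability is $\nu_t(u)+O(2^{-12H})$. As $\nu_t(u)\ge2^{-4H}$, the lemma follows.
\end{proof}

\subsection{Discrepancy and dimension}

By Lemma~\ref{le:law}, each test becomes a supermartingale when its factors are divided by $1+N^{-2}$. There are at most $BN^4$ tests, each with at most $N$ factors. By the maximal inequality, with probability at least $1/2$ none exceeds $N^5$ during the stage. In every stage we condition on this event, and we let $x$ be the number with the resulting binary digits. These digits are not eventually all $1$, by Lemma~\ref{le:main} in base $2$, so $x$ lies in all the chosen intervals.

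Every base has the form $b^r$, with $b$ not a perfect power. The indicators of the residue classes modulo $r$ are combinations of finitely many weights, and from some stage on all the corresponding tasks are served. Only $O(JM)$ positions of a stage lie outside the slots covered by Lemma~\ref{le:law}. So the sum of $g_n$ over a residue class, in any interval of positions of the stage, is $O(M^{3/2})$. The constant does not depend on the stage.

Let $\alpha\in[0,1)\cap b^{-m}\mathbb Z$ have first digit $\alpha_1$, and put $\alpha'=\{b\alpha\}$. For $y=0.y_1y_2\dots$,
\[
\one[y<\alpha]-\alpha=\sum_{a<\alpha_1}g_{a,1}(y)+g_{\alpha_1,\alpha'}(y)+\frac1b\big(\one[\{by\}<\alpha']-\alpha'\big).
\]
Let $\mathcal D$ be the maximum of $|\sum_n(\one[\{b^nx\}<\alpha]-\alpha)|$ over these $\alpha$, residue classes and intervals. The identity gives $\mathcal D\le CM^{3/2}+(\mathcal D+1)/b$, so $\mathcal D=O(M^{3/2})$. By monotonicity this extends to all $\alpha$, at a cost of $Nb^{-m}\le1$. Since $M$ doubles from stage to stage, the sum of these bounds over the stages up to position $n$ is $O((\log n)^{3/2})$. This is the discrepancy bound of Theorem~\ref{th:upper}.

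Consider the law of $x$. A round multiplies its density by at most $2^{3H}$. The initial choice and the conditioning in a stage multiply it by $2^{O(JM)}$. So a binary interval of length $2^{-n}$ has measure at most $2^{-n+3n/J+O(J\log n)}$. By the mass distribution principle, the numbers obtained form a set of Hausdorff dimension at least $1-3/J$. As $J$ is arbitrary, the dimension statement follows.

\subsection{Computational complexity}

Take $J=200$. We remove the randomness by the method of conditional expectations. Let $\Phi_j$ be the expectation, given $\Omega_j$, of the sum of all the normalized tests, taken over the slots attached to rounds before $\min(j,j_1-1)$. Then $(\Phi_j)$ is a supermartingale, and $\Phi_{j_0}\le BN^4$. A stream has one slot in every second round, so every value of a normalized test is a summand of some $\Phi_j$. It therefore suffices to choose $\Omega_{j+1}$ with $\Phi_{j+1}\le\Phi_j+1$. This needs a search over two rounds, that is, over $N^{O(1)}$ intervals. The resonant rounds and $B$ are also found in $N^{O(1)}$ operations.

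It remains to evaluate the laws and the tests. In Lemma~\ref{le:markov}, $\mu_\theta(v)$ depends only on variables whose interior occurs in $v$. These involve $m^{O(1)}$ stacks, each with $m^{O(1)}$ places. So the rational numbers $\bar\kappa(w)$ and $\mu_\theta(v)$ can be tabulated exactly in time $\exp(m^{O(1)})$. The marginal of $\Lambda_W$ on these stacks is obtained by running a Markov chain on $\exp(m^{O(1)})$ states.

Given the digits, the laws, running sums and test factors of a slot are Lipschitz functions of those of earlier slots, with constant $\exp(m^{O(1)})$. Indeed, our truncations are Lipschitz, and the probabilities by which we divide are at least $N^{-O(1)}$. Over at most $N$ slots, a working precision of $N^2$ bits is therefore enough. A stage takes $\exp((\log N)^{O(1)})$ bit operations, and the $n$th digit is fixed in a stage with $N=O(n^2)$. This completes the proof of Theorem~\ref{th:upper}.\qed

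\section{Proof of Theorem~\ref{th:lower}}

\begin{lemma}\label{le:count}
For $b\ge2$ and $h>0$ there is $\eps>0$ such that the following holds for large $m$ and $N=b^m$. The set of $x\in[0,1)$ with $tD_t(x,b)\le\Delta:=\eps m^{3/2}$ for all $t\le N$ meets fewer than $b^{hN}$ of the $b$-adic intervals of length $b^{-N}$.
\end{lemma}

The lemma implies Theorem~\ref{th:lower}. For each $m_0$, the numbers that satisfy its hypothesis for all $m\ge m_0$ form a set of upper box dimension at most $bh$. These countably many sets cover, modulo $1$, the exceptional set in base $b$, and $h$ is arbitrary.

\begin{proof}[Proof of Lemma~\ref{le:count}]
Suppose not. Choose $x=0.x_1x_2\dots$ uniformly from at least $b^{hN}$ such numbers with distinct prefixes of length $N$. Let $\mathcal F_n$ be generated by the first $n$ digits, and put $y_s=\{b^sx\}$. By the chain rule for entropy there are $v=v(b,h)>0$ and a digit $a$ such that
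\[
\xi_n=\one[x_n=a]-\mathbb P(x_n=a\mid\mathcal F_{n-1})\qquad\text{satisfies}\qquad\sum_{n\le N}\E\xi_n^2\ge vN.
\]
Fix $r$ with $3b^{-r}\le v/20$. Let $\mathcal K$ be the set of multiples of $r+1$ in $[m/4,m/2]$. Put
\[
K=\lceil\eps m\rceil,\qquad L=\sqrt\eps\,m,\qquad T_k=Kb^k,\qquad\ex_k(d)=\#\{0\le i\le k:\ |d|\le T_i\}.
\]
In this proof $C$ depends only on $b$. We shall show that the fluctuations $\xi_n$ cannot be cancelled in time at all levels of $\mathcal K$.

\emph{Step 1: close repetitions are rare.} Let $w_{n,k}=x_{n-k}\dots x_{n-1}$. Call $(n,n',k)$ a \emph{split} if $k\le m/2$, $k<n,n'\le N+k$, $w_{n,k}=w_{n',k}$ and $x_n\ne x_{n'}$. We claim that
\begin{equation}\label{eq:splits}
\sum_{\text{splits}}\ex_k(n-n')\le C\eps m^2N.
\end{equation}
The pair $(n-k,n'-k)$ determines $k$. So the sum is at most $\sum_{i\le m/2}\mathcal P_i$, where $\mathcal P_i$ counts the pairs $0\le s,s'<N$ with $|s-s'|\le T_i$ and $|y_s-y_{s'}|\le b^{-i}$.

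Put $\sigma(j,j')=\sum_{s<N}\exp(2\pi\mathrm i(js/N+j'y_s))$ and $\langle j\rangle=\max(1,|j|)$. The number of points $(s/N,y_s)$ in any rectangle of the torus differs from $N$ times its area by at most $C\Delta$. Parseval's identity, averaged over the side lengths, gives
\[
\sum_{(j,j')\ne0}\frac{|\sigma(j,j')|^2}{\langle j\rangle^2\langle j'\rangle^2}\le C\Delta^2.
\]
Majorizing by Fej\'er kernels gives $\mathcal P_i\le C(K/N)\sum|\sigma(j,j')|^2$, summed over $|j|\le N/T_i$ and $|j'|\le b^i$. A given frequency occurs for at most $C(N/(K\langle j\rangle\langle j'\rangle))^2$ values of $i$. Hence $\sum_i\mathcal P_i\le CN(mK+\Delta^2/K)$, which proves \eqref{eq:splits}.

For $m<n\le N$ and $k\in\mathcal K$, call $(n,k)$ \emph{admissible} if $w_{n,\lfloor m/4\rfloor}$ has no period at most $m/8$ and
\begin{equation}\label{eq:adm}
\sum_{m<n'<n,\ w_{n',k}=w_{n,k}}\ex_k(n-n')\le L.
\end{equation}
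This event lies in $\mathcal F_{n-1}$. By the discrepancy bound, the first condition fails for $o(N)$ values of $n$. For $n'<n$ we have $\mathbb P(x_n\ne x_{n'}|\mathcal F_{n-1})\ge\E[\xi_n^2|\mathcal F_{n-1}]$. So \eqref{eq:splits} and Markov's inequality give
\begin{equation}\label{eq:var}
\sum_{n,k}\E\big[\xi_n^2\,\one[(n,k)\text{ admissible}]\big]\ge|\mathcal K|vN-C\sqrt\eps\,mN.
\end{equation}

\emph{Step 2: a Riesz product.} Fix $1\le t\le N$. For $k\in\mathcal K$ and a word $w$ of length $k$, consider the admissible $(n,k)$ with $w_{n,k}=w$ and $T_k/4<t-n\le T_k/2$. By \eqref{eq:adm} there are at most $L+1$ of them. Put $\eta=1/(4\sqrt{L+1})$. Let $\phi_w$ be the sum of the corresponding $\eta\xi_n$, stopped as soon as its modulus exceeds $1/2$. Let $\iota_{t,n,k}$ be the $\mathcal F_{n-1}$-measurable indicator that $\xi_n$ is included in one of these sums. Stopping has probability at most $4\E\phi_w^2$, so it removes at most a quarter of the expected sum of the $\xi_n^2$.

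Let $f_w(\alpha)$ be $-1$ if the expansion of $\alpha$ begins with $wa0^r$, let it be $1$ if the expansion begins with $wa(b-1)^r$, and let it be $0$ otherwise. Put
\[
\Psi_{>k}=\prod_{k'\in\mathcal K,\ k'>k}\Big(1+\sum_{|w|=k'}\phi_wf_w\Big),\qquad\Psi=\Psi_{>0}.
\]
Let $\int$ denote the average over $\alpha\in[0,1)\cap b^{-m}\mathbb Z$. Then $\Psi\ge0$ and $\int\Psi=1$. For $k\in\mathcal K$, the product $\Psi_{>k}$ has mean $1$ on each $b$-adic interval of length $b^{-k-r-1}$. Hence, for $|w|=k$,
\[
F_{t,w}(y)=b^{k+r+1}\int\one[y<\alpha]\,f_w\Psi_{>k}
\]
lies in $[0,1]$, depends on $m$ digits of $y$, and vanishes unless $y$ begins with $wa$. If $y$ does begin with $wa$, it equals $1$ unless the next $r$ digits are all $0$ or all $b-1$. Moreover, $\Psi_{>k}$ is determined before the first term of $\phi_w$.

Integrate $\Psi-1=\sum_w\phi_wf_w\Psi_{>|w|}$ against $\sum_{s<t}(\one[y_s<\alpha]-\alpha)$. The result is at most $2\Delta$. Take expectations, which removes the terms coming from $-\alpha$, and sum over $t$. We obtain
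\begin{equation}\label{eq:S}
\mathcal S:=\sum_{t,k,n}\ \sum_{0\le s<t}\frac1{T_k}\E\big[\iota_{t,n,k}\,\xi_n\,F_{t,w_{n,k}}(y_s)\big]\le\frac{2\Delta Nb^{r+1}}{\eta K}\le Cb^r\eps^{1/4}mN.
\end{equation}

\emph{Step 3: a lower bound for $\mathcal S$.} Put $n'=s+k+1$. The integrand vanishes unless $w_{n',k}=w_{n,k}$ and $x_{n'}=a$. A given $(n,k)$ is in range for at most $T_k$ values of $t$, and for at least $T_k/5$ values if $n\le N-T_k$. We distinguish three kinds of terms.

If $n'=n$, then $F_{t,w_{n,k}}(y_s)=\one[x_n=a]$, except for at most $3b^{-r}N$ values of $n$. By \eqref{eq:var}, these terms contribute at least
\[
|\mathcal K|N(v/10-3b^{-r})-C\sqrt\eps\,mN\ge|\mathcal K|vN/20-C\sqrt\eps\,mN.
\]

If $n'\ne n$ and $\ex_k(n-n')>L$, the integrand can be negative only at a split. By \eqref{eq:splits}, these terms contribute at least $-C\sqrt\eps\,mN$.

In the remaining terms $|n-n'|>m$. Those with $n'<n$ vanish, since the factor multiplying $\xi_n$ is $\mathcal F_{n-1}$-measurable. The others have $n'>n$ and $1\le\ex_k(n'-n)\le L$. Divide the values of $s$ into groups of $m$ consecutive integers. For one group, let $u$ be the word of $2m$ digits that contains the first $m$ digits of each $y_s$. The group contributes $\sum_n\E[\xi_nA_n]$, where $A_n$ is determined by $\mathcal F_{n-1}$ and $u$. Here $0\le A_n\le|\mathcal A_n|$, and $\mathcal A_n$ is the set of $(k,s)$ of the present kind, with $s$ in the group, $(n,k)$ admissible and $w_{n',k}=w_{n,k}$.

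For fixed $n$, the positions $n'$ that occur lie in an interval of length $2m$. By admissibility they are more than $m/8$ apart, so there are at most $17$ of them. For fixed $n$ and $n'$, at most $\ex_k(n'-n)$ of the levels that occur are at most $k$. Hence
\[
A_n^2\le C\sum_{(k,s)\in\mathcal A_n}\ex_k(n'-n).
\]
Fix $(k,s)$, and let $n^*$ be the last $n$ with $(k,s)\in\mathcal A_n$. For the earlier ones, $\ex_k(n'-n)\le\ex_k(n^*-n)$. By \eqref{eq:adm} for $n^*$, the sum of $\ex_k(n'-n)$ over all these $n$ is at most $2L$. Thus $\sum_nA_n^2\le Cm^2L$.

On the other hand, Pinsker's inequality and the chain rule for mutual information give
\[
\sum_n\E\big(\E[\xi_n\mid\mathcal F_{n-1},u]\big)^2\le\frac12\sum_nI(x_n;u\mid\mathcal F_{n-1})\le m\log b.
\]
By the Cauchy--Schwarz inequality, the group contributes at most $Cm^{3/2}\sqrt L=C\eps^{1/4}m^2$ in modulus. There are at most $2N/m$ groups.

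Altogether $\mathcal S\ge|\mathcal K|vN/20-C\eps^{1/4}mN$, where $|\mathcal K|\ge m/(5(r+1))$. This contradicts \eqref{eq:S} if $\eps$ is small in terms of $b$ and $h$.
\end{proof}

\end{document}
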